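\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\glN}{\mathfrak{gl}_N}
\newcommand{\cS}{\mathcal{S}^N}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\KhR}{\mathrm{KhR}}
\newcommand{\CC}[1]{\llbracket #1\rrbracket}
\newcommand{\ev}[1]{\langle #1\rangle}

\begin{document}

\title{The Thurston norm from Khovanov--Rozansky link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\glN$ skein lasagna module of $Y\times[0,1]$ detects the
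Thurston norm of $Y$, for every compact oriented 3-manifold $Y$ and every
$N\geq 2$.

The proof flattens lasagna fillings to linear combinations of foams embedded
in $Y$. It uses neither foliations nor analysis.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Thurston's norm \cite{T} measures the complexity of the simplest embedded
surface in a homology class of a 3-manifold. Kronheimer--Mrowka \cite{KM} proved
that it is determined by the Seiberg--Witten equations, and Ozsv\'ath--Szab\'o
\cite{OS} proved the same for Heegaard Floer homology. Both theorems rest on
Gabai's taut foliations \cite{G1} and on their perturbation to contact
structures by Eliashberg--Thurston \cite{ET}. Khovanov homology is a
combinatorial theory that also bounds the genus of surfaces, as Rasmussen
\cite{Ra} discovered. Morrison--Walker--Wedrich \cite{MWW1} extended it, along
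with the $\glN$ homologies of Khovanov--Rozansky \cite{KR}, to \emph{skein
lasagna modules} of smooth 4-manifolds, and Ren--Willis \cite{ReW} and
Morrison--Walker--Wedrich \cite{MWW2} derived genus bounds in arbitrary
4-manifolds from these. Such bounds can be vacuous, and the modules can be zero,
as happens for $S^2\times S^2$ \cite{ReW}. This raises the question whether the
combinatorial theory detects the Thurston norm, as its analytic counterparts do.
To our knowledge it has not even been known whether the skein lasagna module of
a thickened 3-manifold is always non-zero.

In this article we answer both questions positively. Let $Y$ be a compact
connected oriented 3-manifold, possibly with boundary, and let $I=[0,1]$. For a
closed oriented surface $S$, let $\chi_-(S)$ be the sum of $-\chi$ over the
components that are not spheres. The Thurston norm $\|\alpha\|$ of
$\alpha\in H_2(Y;\Z)$ is the minimum of $\chi_-$ over embedded representatives
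in $Y$. We call $\alpha$ \emph{spherical} if it is a sum of classes of embedded
spheres, and we write $g(\alpha)$ for the minimal genus of a connected smooth
representative in $Y\times I$. The filtration on the deformed $\glN$ skein
lasagna module gives a number $s_N(\alpha)=s_N(Y\times I;\alpha)$, a priori
possibly $-\infty$; see Definition~\ref{def:s}. For $N=2$ it is the lasagna
$s$-invariant of Ren--Willis.

\begin{thm}\label{thm:main}
Let $N\geq 2$ and $\alpha\in H_2(Y;\Z)$. If $\alpha$ is spherical, then
$s_N(\alpha)=0$. Otherwise
\[
\|\alpha\|+2\;\leq\; s_N(\alpha)\;\leq\; 2g(\alpha).
\]
In either case,
\[
\|\alpha\|=\lim_{n\to\infty}\frac{s_N(n\alpha)}{n}.
\]
\end{thm}

The two bounds agree when $\alpha$ has a connected norm-minimizing
representative. Gabai \cite{G3} showed that the zero surgery $S^3_0(J)$ on a
non-trivial knot is irreducible, and that a capped-off Seifert surface of
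minimal genus is norm-minimizing. This gives the following.

\begin{cor}
For every knot $J\subset S^3$, the value of $s_N$ on a generator of
$H_2(S^3_0(J)\times I)$ is twice the Seifert genus of $J$.
\end{cor}

If $Y$ is irreducible and $\partial Y$ consists of incompressible tori, then
doubling $Y$ doubles the norm of each class in $H_2(Y,\partial Y)$ \cite{EN}. So
Theorem~\ref{thm:main}, applied to the double, detects this norm too.

Norm-minimizing surfaces also survive in the original, undeformed module over
the integers.

\begin{thm}\label{thm:integral}
Let $S\subset Y$ be a closed oriented surface with $\chi_-(S)=\|[S]\|$, and
suppose that no non-empty union of its components represents a spherical class.
Then $S\times\{\frac12\}$ generates an infinite cyclic direct summand of
$\cS(Y\times I;\Z)$. Taking $S=\emptyset$, we have $\cS(Y\times I;\Z)\neq 0$ for
every $Y$ and every $N\geq 2$.
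\end{thm}

Modulo spherical classes, every class has such a representative: discard
components from a norm-minimizing surface.

\subsection*{Flattening}
Our proof reads a surface in $Y\times I$ as a movie in which time is a Morse
function on $Y$, and $I$ only records which strand is on top at a crossing. The
frames are link diagrams on the level surfaces. The Khovanov--Rozansky chain map
of each step is a matrix of foams lying between two level surfaces, so the whole
movie produces a linear combination of closed foams \emph{embedded in $Y$}. Write
$\Sk(Y;k)$ for the skein module of such foams with coefficients in $k$.

\begin{thm}\label{thm:flatten}
There is a $k$-linear map $\Phi\colon\cS(Y\times I;k)\to\Sk(Y;k)$ which sends
$S\times\{\frac12\}$ to $S$, for every decorated closed surface $S\subset Y$. It
preserves the quantum grading for ordinary coefficients, and the quantum
filtration for deformed coefficients.
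\end{thm}

The main difficulty is that the input balls of a lasagna filling can move over
and under the sheets of its surface. We deal with this in \S\ref{sec:pass}, and
construct $\Phi$ in \S\ref{sec:flatten}.

\subsection*{Foams in 3-manifolds}
The Robert--Wagner formula \cite{RoW} evaluates a closed foam as a sum over
colorings. Each coloring determines embedded \emph{bichrome surfaces}, whose
Euler characteristics appear as exponents. In \S\ref{sec:eval} we apply the
formula to foams in $Y$ and split the sum according to homology classes. The
Thurston norm, by its very definition, then bounds the exponents. We deduce
Theorems~\ref{thm:main} and~\ref{thm:integral} in \S\ref{sec:norm}.

\subsection*{Relations to other work}
Ren--Willis \cite{ReW} computed lasagna $s$-invariants for
$\overline{\C P}{}^2$ and for various 2-handlebodies, and gave lower bounds for
4-manifolds that embed in $\#^r\overline{\C P}{}^2$. Homologically diverse
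surfaces are non-zero in the \emph{equivariant} lasagna module of every
4-manifold \cite[Theorem A]{MWW2}, but this implies neither finiteness of the
genus bounds nor non-vanishing of the ordinary module. Other extensions of
Rasmussen's invariant, for particular manifolds, appear in \cite{MMSW,MW}.

The idea of slicing a thickened 3-manifold into thickened surfaces is familiar
from virtual knot concordance. Dye--Kaestner--Kauffman \cite{DKK} used it to
show that Rasmussen's bound for a classical knot persists in $Y\times I$. Foams
in thickened surfaces, and functoriality in that setting, were studied for $N=2$
by Queffelec--Wedrich \cite{QW}. Skein modules of surfaces in 3-manifolds, based
on Bar-Natan's relations \cite{BN}, are due to Asaeda--Frohman \cite{AF}; see
also Kaiser \cite{Ka}. In \S\ref{sec:pass} we adapt the filtration argument that
proves the sweep-around move in \cite[\S3]{MWW1}. A related result on split
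links is due to Gujral--Levine \cite{GL}.

The inequality $\|\alpha\|\leq 2g(\alpha)-2$ for non-spherical classes, which
Theorem~\ref{thm:main} implies, is not new. It is a special case of Gabai's
theorem on singular surfaces \cite{G1}. That theorem does not control lasagna
fillings, whose labels need not come from surfaces, and we do not use it.

\section{Technology}\label{sec:tech}

Here we fix notation and state the results from the literature that we use. Put
$P=\Z[x_1,\dots,x_N]$ with $\deg x_i=2$. Let $R\subset P$ be the ring of
symmetric polynomials and $K$ the field of fractions of $P$.

\subsection{Foams}
We use the $\glN$ webs and foams of \cite{RoW,ETW}. A facet labeled $l$ may be
decorated by a symmetric polynomial in $l$ variables. A \emph{coloring} $c$ of a
foam $G$ assigns an $l$-element subset of $\{1,\dots,N\}$ to each facet labeled
$l$, such that at each seam one subset is the disjoint union of the other two.
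Colorings of webs are defined in the same way.

Let $G\subset\R^3$ be closed. The facets whose color contains $i$ form a closed
oriented surface $G_i$. Those containing exactly one of $i$ and $j$ form a closed
embedded surface $G_{ij}$, oriented as the cycle $G_i-G_j$. Those containing both
form an oriented surface $G_{i\cap j}$ with boundary. Each boundary circle of
$G_{i\cap j}$ is positive or negative, according to the cyclic order of the three
sheets along it, and $\theta^\pm_{ij}$ denotes the number of circles of each
sign. Robert--Wagner \cite{RoW} define
\begin{equation}\label{eq:RW}
\begin{gathered}
\ev{G,c}=\frac{(-1)^{\epsilon(G,c)}\;p(G,c)}
{\prod_{i<j}(x_i-x_j)^{\chi(G_{ij})/2}},\\
\epsilon(G,c)=\sum_i \frac{i\,\chi(G_i)}{2}+\sum_{i<j}\theta^+_{ij},
\end{gathered}
\end{equation}
where $p(G,c)$ is the product of the decorations, each evaluated on the variables
of its facet. We write $\ev{G,c}^0$ for the same expression with $p(G,c)$
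omitted. The degree of $\ev{G,c}$ is the degree of the foam, which is additive
under gluing. The evaluation $\sum_c\ev{G,c}$ lies in $R$. An $R$-linear
combination of foams in a ball is declared to be zero if all its closures
evaluate to zero. We need two facts.

\begin{enumerate}
\item[(F1)] For a closed planar web $W$, the module $\cF(W)$ of foams from
$\emptyset$ to $W$ is free of finite rank, and $W$ is isomorphic to
$\cF(W)\otimes\emptyset$ in the foam category. The space $\cF(W)\otimes_R K$ is a
direct sum of lines, one for each coloring of $W$, on which decorations act by
evaluation \cite{RoW,ETW,RsW}. In particular, every coloring of $W$ extends over
some foam.
\item[(F2)] A \emph{Kempe move} exchanges $i$ and $j$ on the facets of one
component $S$ of $G_{ij}$. For $G\subset\R^3$ and $\{i,j\}=\{1,2\}$, it changes
$\epsilon(G,c)$ by $\chi(S)/2$ modulo $2$, and it preserves
$\chi(G_{1l})+\chi(G_{2l})$ for each $l\geq 3$ \cite[\S2]{RoW}.
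\end{enumerate}

\subsection{Link homology}
We follow the conventions of \cite[\S2.3]{MWW1}. The complex $\CC{T}$ of a tangle
diagram is a tensor product over its crossings, with the Koszul sign rule. A
crossing has a \emph{parallel} resolution in homological degree $0$, and a
resolution with a \emph{thick} edge, labeled $2$, in degree $\pm1$. The
differential between them is a zip or an unzip foam. Edges labeled $1$ are
\emph{thin}. The endomorphisms of a thin strand form the algebra
$A=R[X]/\prod_i(X-x_i)$, where $X$ is the dot. For a link diagram $D$ we put
$C(D)=\cF\CC{D}$.

\begin{enumerate}
\item[(F3)] Each step of a movie has a local chain map of homological degree
zero, and movies of isotopic tangle cobordisms give homotopic maps \cite{ETW}.
Planar isotopies and Morse moves are sent to their traces, regarded as foams.
Births and deaths have quantum degree $1-N$, saddles have degree $N-1$, and
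Reidemeister II and III maps have degree $0$. The degree of a Reidemeister I map
is a fixed multiple of the change in writhe.
\item[(F4)] Up to homotopy, a dot slides through a crossing. Up to homotopy
equivalence, a strand slides across a thick edge \cite{ETW}.
\item[(F5)] Consider a braid-like Reidemeister III move in which a strand passes
over, or under, a crossing. Its chain map has a representative that does not
raise the homological degree contributed by that crossing, and whose component
between the parallel resolutions of that crossing is the identity. These are the
maps with $y=0$ displayed in \cite[\S3.5]{MWW1}.
\end{enumerate}

We specialize along a ring homomorphism $P\to k$, $x_i\mapsto\lambda_i$. For
\emph{ordinary} coefficients, $k=\Z$ and all $\lambda_i=0$. For \emph{deformed}
coefficients, $k=\C$ and the $\lambda_i$ are distinct. For $N=2$ we also allow
Lee's choice $k=\Q$, $\lambda=(1,-1)$. With deformed coefficients the quantum
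grading becomes an increasing filtration. Link homology $\KhR$ is the homology
of $C(D)\otimes_R k$.

\subsection{Skein lasagna modules}
A \emph{lasagna filling} $F$ of an oriented 4-manifold $M$, with empty boundary
link, consists of disjoint input balls $B_j\subset M$, a compact framed oriented
surface $\Sigma$ in their complement whose boundary is a union of links
$L_j\subset\partial B_j$, and labels $v_j\in\KhR(\partial B_j,L_j)$. Its quantum
degree is
\[
\deg F=(1-N)\chi(\Sigma)+\sum_j\deg v_j .
\]
One defines fillings of a 4-ball with boundary link $L$ in the same way. They
have an evaluation in $\KhR(S^3,L)$, which is invariant under isotopy
\cite[Theorem 5.2]{MWW1}, \cite[\S2]{MWW2}. To compute it, one joins the input
balls by a tree disjoint from $\Sigma$, regards $\bigotimes v_j$ as a class for
the split union of the $L_j$, and applies the resulting cobordism map. The module
$\cS(M;k)$ is spanned by fillings, modulo isotopy, multilinearity in the labels,
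and the \emph{skein relation}, which replaces a labeled input ball by any filling
of that ball that evaluates to the label. A decoration on $\Sigma$ is shorthand
for an input ball labeled by a decorated disk.

Now take $M=Y\times I$ and deformed coefficients. The intersection form vanishes,
so every closed oriented surface $S\subset M$ can be framed. Decorate each
component of $S$ by the idempotent
\[
\pi=\prod_{j\geq 2}\frac{X-\lambda_j}{\lambda_1-\lambda_j}.
\]
Up to a non-zero scalar, the resulting element $e(\alpha)\in\cS(M;k)$ depends
only on $\alpha=[S]$; see \cite[Theorem C]{MWW2} together with the
$\mathfrak{gl}_1$ computation there, and \cite[\S1.2]{ReW} for Lee's
coefficients.

\begin{defn}\label{def:s}
We define $s_N(\alpha)$ as the infimum of $d/(N-1)$ over all $d$ such that
$e(\alpha)$ is a linear combination of fillings of degree at most $d$.
\end{defn}

Our results hold for every choice of deformed coefficients. A connected surface
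of genus $g$ decorated by $\pi$ has degree at most $(N-1)(2g-2)+2(N-1)$. Hence
\begin{equation}\label{eq:upper}
s_N(\alpha)\leq 2g(\alpha).
\end{equation}

\section{Passing a link across a strand}\label{sec:pass}

This section supplies the one property of link homology that we need and that
does not follow formally from functoriality. Place a link diagram $D$ next to an
oriented strand. By (F1), the complex of this tangle is $C(D)$ tensored with the
strand, whichever side $D$ is on. Pulling the strand across $D$, entirely over it
or entirely under it, therefore induces an $A$-linear chain map
\[
\varphi_D\colon C(D)\otimes_R A\to C(D)\otimes_R A .
\]

\begin{prop}\label{prop:pass}
The map $\varphi_D$ is homotopic to the identity.
\end{prop}

We fix one of the two versions, over or under. The proof is the same for both.

\subsection{Reduction to braid closures}

\begin{lem}\label{lem:unlink}
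Whether Proposition~\ref{prop:pass} holds for $D$ depends only on the link that
$D$ represents. It holds for unlinks.
\end{lem}
\begin{proof}
By (F3), the maps $\varphi_D$ commute up to homotopy with the Reidemeister maps
of $D$. This gives the first claim. For a crossingless diagram, $C(D)$ is
generated under dots by the cup foam. Creating circles on one side of the strand
and then passing them across is isotopic to creating them on the other side. So
$\varphi_D$ fixes the cup foam by (F3), and it commutes with dots by (F4).
\end{proof}

We may thus take $D$ to be a closed braid diagram. Reversing the movie inverts
$\varphi_D$, so we may also choose the side on which $D$ starts. We arrange that
the moving strand passes the upper closure arcs by Reidemeister II moves, then
each crossing of $D$ by a move as in (F5), and then the lower closure arcs by
Reidemeister II moves. We use the representatives from (F5).

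\subsection{Diagonalization}
Call the crossings of $D$ \emph{internal}. No step of the movie raises the
homological degree contributed by the internal crossings. In the first and last
frames all crossings are internal, and $\varphi_D$ has homological degree zero.
Hence only those components that preserve the resolution of every internal
crossing contribute, and
\[
\varphi_D=\bigoplus_W\varphi_W,
\]
where $W$ runs over the resolutions of $D$. The endomorphism $\varphi_W$ of
$\cF(W)\otimes_R A$ is a composite of Reidemeister II maps and one chain map
$\psi_+$ or $\psi_-$ for each thick edge. Here $\psi_\pm$ moves the strand across
a thick edge that came from a crossing of sign $\pm$. A crossing that is resolved
in parallel contributes the identity, so deleting it from $D$ does not change
$\varphi_W$. Since $\varphi_W$ is a map between complexes with a single term, it
depends only on the homotopy classes of its factors.

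Each factor is supported in a disk, and by (F4) a dot on a thin edge of $W$ can
be slid out of that disk. So $\varphi_W$ commutes with all such dots. By (F1) the
space $\cF(W)\otimes_R A\otimes_R K$ is a sum of lines indexed by a coloring $c$
of $W$ and a color $i$ of the strand, and the dots separate these lines.
Therefore $\varphi_W$ acts on each line by a scalar $\mu(W,c,i)\in K$. As
$\cF(W)\otimes_R A$ is free over $R$, it is enough to show that all these scalars
equal $1$.

\subsection{The eigenvalues}
The two incoming legs of a thick edge carry distinct colors. Call the edge
\emph{straight} for $c$ if its two left legs have the same color, and
\emph{crossed} otherwise.

\begin{lem}\label{lem:unzip}
Let $(W',c')$ be obtained from $(W,c)$ by unzipping a straight edge. Then
$\mu(W,c,i)=\mu(W',c',i)$.
\end{lem}
\begin{proof}
Up to sign, a zip followed by an unzip is the difference of the dots on the two
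parallel strands. This is non-zero on the line of $c'$. So the zip and the unzip
both restrict to isomorphisms between the two lines. One of them is, up to sign,
a component of the differential, which commutes with $\varphi_D$.
\end{proof}

\begin{lem}\label{lem:signs}
The maps $\psi_+$ and $\psi_-$ are homotopic.
\end{lem}
\begin{proof}
They are degree zero maps between the same two complexes. By (F4) these complexes
are homotopy equivalent, and each is the composite of an invertible braid complex
with the web consisting of a thick edge and a separate strand. The degree zero
endomorphisms of this web are the integer multiples of the identity. Hence
$\psi_\pm\simeq\eta_\pm\psi$ for a fixed map $\psi$ and integers $\eta_\pm$.

Let $D$ be the closure of the 2-strand braid with a single crossing of sign
$\pm$, and let $W$ be its thick resolution. The thick edge is straight for every
coloring, so $\varphi_W$ is the identity by Lemmas~\ref{lem:unzip}
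and~\ref{lem:unlink}. It is also $\eta_\pm$ times a map that does not depend on
the sign. Thus $\eta_+=\eta_-$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pass}]
Fix $(W,c,i)$. By Lemma~\ref{lem:unzip} we may assume that all thick edges are
crossed. Delete the crossings of $D$ that are resolved in parallel in $W$. Now
$c$ colors the components of $D$, and the two strands at each crossing have
different colors. By Lemma~\ref{lem:signs} we may change crossings so that the
larger color is always on top. Then the circles of each color form a crossingless
diagram at a height of their own, so $D$ represents an unlink.

The differential commutes with the dots on the legs of a thick edge. On the line
of $(W,c,i)$ the dots on the two left legs act by different scalars, whereas on
the unzipped web they act equally. So no component of the differential enters or
leaves this line, and the line spans a non-zero class in the homology over $K$.
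By Lemma~\ref{lem:unlink}, $\varphi_D$ fixes this class. Hence $\mu(W,c,i)=1$.
\end{proof}

\section{Flattening}\label{sec:flatten}

We now prove Theorem~\ref{thm:flatten}.

\subsection{Foam skein modules}
Let $\Sk(Y)$ be the graded $R$-module spanned by closed foams in the interior of
$Y$, modulo isotopy and the foam relations in all balls in $Y$. Put
$\Sk(Y;k)=\Sk(Y)\otimes_R k$.

Fix a Morse function $h$ on $Y$, which we call \emph{time}, with $\partial Y$ as
its top level set if $\partial Y\neq\emptyset$. For a regular value $t$ and a web
$W$ in $Y_t=h^{-1}(t)$, let $V_t(W)$ be the skein module over $k$ of foams in
$h^{-1}(-\infty,t]$ with boundary $W$. A link diagram $D$ on $Y_t$ then has a
complex $V_t(D)$, formed from its cube of resolutions by attaching zip and unzip
foams in a collar. Chain maps and homotopies between tangle complexes in a disk
of $Y_t$ induce chain maps and homotopies between these complexes.

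Orient $Y_t$ as a boundary, and orient $Y\times I$ locally as
$Y_t\times I\times[t,t+\delta]$. This is no restriction, since reflecting $I$
reverses the orientation and acts trivially on homology.

\subsection{Movies}
The \emph{shadow} of a subset of $Y\times I$ is its projection to $Y$. A
\emph{box} is a set $\Delta\times I'\times[a,b]$, where $I'\subset I$ is an
interval and $\Delta\times[a,b]\subset Y$ is a disk times an interval, with $h$
as the last coordinate.

\begin{defn}
A filling is in \emph{movie position} if the following hold.
\begin{itemize}
\item Each input ball is a box. Its link lies in the face at the final time, with
a blackboard-framed diagram $D_j$, and $\Sigma$ leaves it in the direction of
increasing time.
\item The shadows of the input balls are disjoint. They meet the shadow of
$\Sigma$ only in the diagrams $D_j$.
\item The shadow of $\Sigma$ misses the critical points of $h$, and $\Sigma$ is
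otherwise generic.
\end{itemize}
\end{defn}

After shrinking its input balls, every filling can be isotoped into movie
position. Slicing then gives a movie of link diagrams on the surfaces $Y_t$,
which begins and ends with the empty diagram. To Reidemeister moves, Morse moves
and planar isotopies we assign the maps of (F3). When $t$ passes a critical
value, the level surface changes away from the diagram, and we extend all foams
by products. At an \emph{input event} the diagram $D_j$ appears in an empty disk,
and we insert there a cycle in $C(D_j)\otimes_R k$ that represents $v_j$.

The composite is a chain map from $k$ to $\Sk(Y;k)$. We define $\Phi(F)$ as the
image of $1$. Both complexes are concentrated in homological degree zero, so
$\Phi(F)$ is unchanged if any step is altered by a homotopy. In particular, it
does not depend on the cycles representing the labels. Clearly
$\Phi(S\times\{\frac12\})=S$ for a decorated surface $S\subset Y$.

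\begin{lem}\label{lem:degree}
The element $\Phi(F)$ is a combination of foams of degree $\deg F$ for ordinary
coefficients, and of degree at most $\deg F$ for deformed coefficients.
\end{lem}
\begin{proof}
The inputs contribute $\sum_j\deg v_j$ and the Morse moves contribute
$(1-N)\chi(\Sigma)$. It remains to see that the Reidemeister I moves contribute
zero. Let $w$ be the sum of the writhes of the $D_j$. The movie begins and ends
with writhe zero, so these moves change the writhe by $-w$ in total. Cap off each
$L_j$ by a Seifert surface in $B_j$. As $\Sigma$ is framed, the resulting closed
surface has self-intersection $\pm w$. The intersection form of $Y\times I$
vanishes, so $w=0$.
\end{proof}

\subsection{Invariance}

\begin{lem}\label{lem:box}
Let $F$ be a filling of a box, in movie position, whose boundary link lies in the
final face and has diagram $D$. Then the cycle in $C(D)\otimes_R k$ produced by
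the movie represents the evaluation of $F$.
\end{lem}
\begin{proof}
If all input events occur side by side at the start of the movie, this is the
definition of the evaluation. In general, we can replace an input event in some
region of a diagram by an input event in an adjacent region, followed by a pass
over the strand between them. This changes $F$ by an isotopy, so it preserves the
evaluation. By Proposition~\ref{prop:pass} it preserves the class of the cycle.
In this way we move all input events into a collar of $\partial\Delta$ that the
rest of the movie avoids. From there we move them to the start.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flatten}]
In view of Lemma~\ref{lem:degree}, we need only show that $\Phi$ respects the
relations of $\cS(Y\times I;k)$. It is multilinear in the labels. A filling of an
input box can be put in movie position inside that box, so Lemma~\ref{lem:box}
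gives the skein relation.

Consider an isotopy $F_\tau$ between two fillings in movie position. By
Lemma~\ref{lem:box}, we are free to change $F_0$ and $F_1$ by isotopies supported
in slightly enlarged boxes around their inputs. We first use this to shrink the
input balls, so that they remain small for all $\tau$. By general position their
centers avoid the arcs $\{p\}\times I$, for $p$ a critical point of $h$. Next,
choose for each input a path of boxes with the same centers, starting from the
given box. By isotopy extension, a family of diffeomorphisms supported near the
centers carries the moving input balls onto these boxes. We may thus assume that
for all $\tau$ each input, together with a short collar of its link, is a box
with a fixed diagram and a fixed label. We shrink the inputs once more, keeping
$\Sigma$ near each of them a fixed cone that opens towards the future. For the
purposes of general position they can now be treated as points.

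Away from the inputs and the critical points of $h$, we are in the local
situation analyzed by Carter--Saito and Carter--Rieger--Saito \cite{CS,CRS};
compare \cite{QW}. The shadow of an input and a critical point of $h$ are points
of $Y$, so in a generic one-parameter family they meet the shadow of $\Sigma$
only by crossing a single smooth sheet. Hence the movie changes by deformations
through generic movies and by finitely many moves of the following kinds.
\begin{enumerate}
\item Two events with disjoint supports exchange their order. One of them may be
a critical point of $h$.
\item A movie move takes place over a small ball in $Y$ that contains no input.
\item An input passes over or under a single sheet.
\item The shadow of a single sheet passes through a critical point of $h$.
\end{enumerate}
In case (1) the two maps commute. For two inputs this holds with the Koszul sign,
which is also part of the tensor product of their labels. Case (2) is (F3), and
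case (3) is Proposition~\ref{prop:pass}. In case (4), choose a small ball around
the critical point which the shadow of $\Sigma$ meets in one embedded disk. Only
planar isotopies and Morse moves occur in this ball, and these are sent to their
traces. So every foam occurring in $\Phi(F)$ meets the ball in exactly this disk,
and the move changes these foams by an isotopy in $Y$.
\end{proof}

\section{Evaluating foams in 3-manifolds}\label{sec:eval}

We next construct functionals on $\Sk(Y)$ and bound their degrees. Let $H$ be the
quotient of $H_2(Y;\Z)$ by the spherical classes. The Thurston norm is
subadditive and homogeneous \cite{T}, and it vanishes on spheres. So it descends
to $H$, where it takes even values.

The ingredients of \eqref{eq:RW} are defined locally, using only the orientation
of the ambient space. Thus $\ev{G,c}$ makes sense for a closed colored foam in
$Y$. Put $[c]=([G_1],\dots,[G_N])\in H^N$, and for $a\in H^N$ define
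\[
\ev{G}_a=\sum_{[c]=a}\ev{G,c}\in K .
\]

\subsection{Locality}

\begin{lem}\label{lem:local}
Let $(G,c)$ and $(G',c')$ be colored foams in a compact oriented 3-manifold $B$,
with the same colored boundary. Embed $B$ in an oriented 3-manifold, and close up
both foams by the same colored foam $(O,o)$ outside $B$. Then the ratio
\[
\ev{G'\cup O,c'\cup o}^0\big/\ev{G\cup O,c\cup o}^0
\]
depends only on $(G,c)$ and $(G',c')$.
\end{lem}
\begin{proof}
The differences of the Euler characteristics in \eqref{eq:RW} can be computed in
$B$. It remains to consider the parity of $\theta^+_{ij}$. The positive circles
are oriented, and they meet $\partial B$ in sets of incoming and outgoing points
that are determined by the colored boundary. Their arcs in $B$ give bijections
$\beta$ and $\beta'$ from the incoming to the outgoing points, for $G$ and $G'$
respectively. The arcs outside give a bijection $\gamma$ in the other direction.
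The positive circles that meet $\partial B$ correspond to the cycles of
$\gamma\beta$ and of $\gamma\beta'$. The numbers of these cycles have the same
parity exactly when $\beta^{-1}\beta'$ is even. This condition does not involve
$\gamma$.
\end{proof}

\begin{prop}\label{prop:welldef}
The assignment $G\mapsto\ev{G}_a$ defines an $R$-linear map $\Sk(Y)\to K$.
\end{prop}
\begin{proof}
Let $Z=\sum_m r_mG_m$ be a relation in a ball $B$. For each coloring $b$ of the
boundary web, fix an undecorated colored foam $(G^b,c^b)$ in $B$ that extends it.
Let $Z_b\in K$ be the sum, over all $m$ and all colorings $c$ of $G_m$ extending
$b$, of $r_m\,p(G_m,c)$ times the ratio of $(G_m,c)$ to $(G^b,c^b)$ from
Lemma~\ref{lem:local}. Since $B$ is a ball, the classes of the monochrome
surfaces do not depend on what lies inside it. So for any foam $O$ outside $B$,
\[
\ev{Z\cup O}_a=\sum_b Z_b\sum_o\ev{G^b\cup O,c^b\cup o},
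\]
where $o$ runs over the colorings of $O$ that extend $b$ and satisfy
$[c^b\cup o]=a$.

The same formula holds in $S^3$, where the left side vanishes for every $O$. Take
$O$ to be the mirror image of $G^b$. By interpolation, there is a $K$-linear
combination of decorations of $O$ that is non-zero on the mirror image of $c^b$
and zero on all other colorings. This shows that $Z_b=0$ for every $b$. Hence
$\ev{Z\cup O}_a=0$ in $Y$ as well.
\end{proof}

\subsection{Symmetry and Kempe moves}
The next two lemmas extend results of \cite{RoW} to foams in $Y$.

\begin{lem}\label{lem:sym}
For every permutation $\sigma$ of $\{1,\dots,N\}$ we have
$\sigma\ev{G,c}=\ev{G,\sigma c}$.
\end{lem}
\begin{proof}
It suffices to treat the transposition of $i$ and $j=i+1$. We have
\[
\chi(G_{ij})=\chi(G_i)+\chi(G_j)-2\chi(G_{i\cap j}),\qquad
\chi(G_{i\cap j})\equiv\theta^+_{ij}+\theta^-_{ij}\pmod 2 .
\]
Replacing $c$ by $\sigma c$ changes $\epsilon$ by
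$(\chi(G_i)-\chi(G_j))/2+\theta^-_{ij}-\theta^+_{ij}$. This is congruent to
$\chi(G_{ij})/2$, which is the sign that $\sigma$ produces in the denominator of
\eqref{eq:RW}.
\end{proof}

\begin{lem}\label{lem:kempe}
Let $c'$ be obtained from $c$ by a Kempe move along a sphere component $S$ of
$G_{ij}$. Then $[c']=[c]$. The ratio $\rho_S=\ev{G,c'}^0/\ev{G,c}^0$ depends only
on the colored foam near $S$. It has no pole along $x_i=x_j$, and it equals $-1$
there.
\end{lem}
\begin{proof}
The move changes $[G_i]$ and $[G_j]$ by $\mp[S]$, which is zero in $H$. It
changes the coloring only in a regular neighborhood $B\cong S^2\times[-1,1]$ of
$S$. By Lemma~\ref{lem:local} we may compute $\rho_S$ after embedding $B$ in
$S^3$ and extending the colored foam over the two complementary balls, which is
possible by (F1). By Lemma~\ref{lem:sym} we may take $\{i,j\}=\{1,2\}$. Then (F2)
gives
\[
\rho_S=-\prod_{l\geq 3}\Big(\frac{x_1-x_l}{x_2-x_l}\Big)^{m_l}
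\]
for some integers $m_l$.
\end{proof}

\subsection{Divisibility}

\begin{prop}\label{prop:div}
For every closed foam $G\subset Y$ and every $a\in H^N$, the element $\ev{G}_a$
lies in $P$ and is divisible by
\[
\prod_{i<j}(x_i-x_j)^{\|a_i-a_j\|/2}.
\]
\end{prop}
\begin{proof}
The only denominators in \eqref{eq:RW} are powers of the pairwise non-associate
primes $x_i-x_j$. So it suffices to fix $i<j$ and show that $\ev{G}_a$ vanishes
to order at least $\|a_i-a_j\|/2$ along $x_i=x_j$.

Kempe moves along the sphere components of $G_{ij}$ preserve the set $G_{ij}$ and
the class $[c]$. They partition the colorings with $[c]=a$ into orbits. Consider
the orbit of a coloring $c$ for which $G_{ij}$ has sphere components
$S_1,\dots,S_r$. Let $p_m$ be the product of the decorations on the facets of
$S_m$, evaluated at $c$, and let $p_m'$ be obtained from it by exchanging $x_i$
and $x_j$. Let $p_0$ be the product of the remaining decorations. The spheres
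have disjoint neighborhoods, so by Lemma~\ref{lem:kempe} the orbit contributes
\[
\ev{G,c}^0\;p_0\prod_{m=1}^r\big(p_m+\rho_{S_m}p_m'\big).
\]
Each of the last $r$ factors vanishes along $x_i=x_j$. The order of vanishing of
the contribution is therefore at least
\[
r-\tfrac12\chi(G_{ij})=\tfrac12\chi_-(G_{ij}).
\]
Finally, $G_{ij}$ is an oriented surface embedded in $Y$ whose class in $H$ is
$a_i-a_j$. Hence $\chi_-(G_{ij})\geq\|a_i-a_j\|$.
\end{proof}

\section{The Thurston norm}\label{sec:norm}

Fix $\alpha\in H_2(Y;\Z)$. Let $a^{(i)}\in H^N$ have $\alpha$ in position $i$ and
zero elsewhere. By Propositions~\ref{prop:welldef} and~\ref{prop:div}, the
formula
\[
\Psi_i(G)=\ev{G}_{a^{(i)}}\Big/\prod_{j\neq i}(x_i-x_j)^{\|\alpha\|/2}
\]
defines an $R$-linear map $\Sk(Y)\to P$ of degree $-(N-1)\|\alpha\|$. It
specializes to a $k$-linear map $\Psi_i\colon\Sk(Y;k)\to k$.

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
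Put $\alpha=[S]$. In a coloring of $S$ with $[c]=a^{(1)}$, the components of any
color $j\neq1$ together represent a spherical class, so there are none. The
hypothesis also excludes sphere components, so $-\chi(S)=\|\alpha\|$. Thus
\[
\ev{S}_{a^{(1)}}=\pm\prod_{j\neq1}(x_1-x_j)^{\|\alpha\|/2},
\]
and $\Psi_1(S)=\pm1$. With ordinary coefficients,
$\Psi_1\circ\Phi\colon\cS(Y\times I;\Z)\to\Z$ is a homomorphism that sends
$S\times\{\frac12\}$ to $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the lower bounds. Let $G$ be a closed foam in $Y$. By
Lemma~\ref{lem:sym}, $\Psi_1(G)$ is symmetric in $x_2,\dots,x_N$, and $\Psi_i(G)$
is obtained from it by exchanging $x_1$ and $x_i$. The polynomials that are
symmetric in $x_2,\dots,x_N$ form the ring $R[x_1]$. So there is a polynomial
$f_G\in R[T]$ with
\[
\Psi_i(G)=f_G(x_i)\ \text{ for all } i,\qquad
2\deg_T f_G\leq\deg G-(N-1)\|\alpha\| ,
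\]
where $f_G=0$ if the right side of the inequality is negative.

Suppose that $e(\alpha)$ is a combination of fillings of degree at most $d$. By
Theorem~\ref{thm:flatten}, $\Phi(e(\alpha))$ is a combination of foams of degree
at most $d$. Hence there is a polynomial $f\in k[T]$ with
\begin{equation}\label{eq:f}
\Psi_i\Phi(e(\alpha))=f(\lambda_i)\ \text{ for all } i,\qquad
2\deg f\leq d-(N-1)\|\alpha\| .
\end{equation}
On the other hand, we can represent $e(\alpha)$ by $S\times\{\frac12\}$ for some
surface $S\subset Y$, with every component decorated by $\pi$. Then
$\Phi(e(\alpha))$ is this decorated surface. As the $\lambda_i$ are distinct, we
can specialize \eqref{eq:RW} term by term. Only the coloring in which every
component has color $1$ contributes. Its class is $a^{(1)}$, and its contribution
is $\pm\prod_{j\neq1}(\lambda_1-\lambda_j)^{-\chi(S)/2}$. Thus
$f(\lambda_1)\neq0$, and \eqref{eq:f} gives $s_N(\alpha)\geq\|\alpha\|$.

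If $\alpha$ is not spherical, then $a^{(i)}\neq a^{(1)}$ for $i\geq2$. So $f$
vanishes at $\lambda_2,\dots,\lambda_N$ and has degree at least $N-1$. Now
\eqref{eq:f} gives $s_N(\alpha)\geq\|\alpha\|+2$.

The upper bound is \eqref{eq:upper}. If $\alpha$ is spherical, we can place
spheres whose classes sum to $\alpha$ at different heights in $Y\times I$ and
tube them into one sphere. Hence $g(\alpha)=0$ and $s_N(\alpha)=0$.

For the limit, choose a norm-minimizing surface for $\alpha$, and let
$S_1,\dots,S_r$ be its components of positive genus. Each has a neighborhood
$S_m\times D^2$ in $Y\times I$, and a smooth map $u_m\colon S_m\to S^1$ that is
surjective on fundamental groups. For $n\geq1$, the surface
\[
\{(p,z)\in S_m\times D^2 : z^n=\tfrac12u_m(p)\}
\]
is a connected, embedded $n$-fold cover of $S_m$. Tubing these $r$ surfaces
together with $n$ parallel copies of each sphere component gives
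$2g(n\alpha)\leq n\|\alpha\|+2r$. Since $\|n\alpha\|=n\|\alpha\|$, we obtain
\[
n\|\alpha\|\leq s_N(n\alpha)\leq n\|\alpha\|+2r .\qedhere
\]
\end{proof}

Since Theorem~\ref{thm:main} applies to fillings with arbitrary labels, it lets
us add Thurston's bound to Rasmussen's. Hedden--Raoux \cite{HR} prove
inequalities of this kind for the $\tau$-invariant.

\begin{cor}
Let $J$ be a knot in the boundary of a 4-ball $B$ in the interior of $Y\times I$.
Suppose that $J$ bounds a connected oriented smooth surface $\Sigma$ outside $B$,
representing a non-spherical class $\alpha$. Then
\[
2g(\Sigma)\geq\|\alpha\|+2+|s(J)| ,
\]
where $s$ is Rasmussen's invariant.
\end{cor}
\begin{proof}
Use Lee's coefficients. Cap off $\Sigma$ by a Seifert surface in $B$ decorated by
$\pi$. The result represents $e(\alpha)$. By \cite{Ra}, the part in $B$ evaluates
to a non-zero multiple of a canonical Lee generator. This has filtration degree
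$1\pm s(J)$, with the sign fixed by the orientation conventions. So $e(\alpha)$
is represented by a filling of degree $2g(\Sigma)\pm s(J)$, and
Theorem~\ref{thm:main} applies. Reflecting $I$ replaces $J$ by its mirror image
and gives the other sign.
\end{proof}

\begin{thebibliography}{MWW2}

\bibitem[AF]{AF} M.~Asaeda and C.~Frohman, \emph{A note on the Bar-Natan skein
module}, Internat. J. Math. 18 (2007).

\bibitem[BN]{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and
cobordisms}, Geom. Topol. 9 (2005).

\bibitem[CRS]{CRS} J.~S.~Carter, J.~H.~Rieger and M.~Saito, \emph{A combinatorial
description of knotted surfaces and their isotopies}, Adv. Math. 127 (1997).

\bibitem[CS]{CS} J.~S.~Carter and M.~Saito, \emph{Reidemeister moves for surface
isotopies and their interpretation as moves to movies}, J. Knot Theory
Ramifications 2 (1993).

\bibitem[DKK]{DKK} H.~A.~Dye, A.~Kaestner and L.~H.~Kauffman, \emph{Khovanov
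homology, Lee homology and a Rasmussen invariant for virtual knots}, J. Knot
Theory Ramifications 26 (2017).

\bibitem[EN]{EN} D.~Eisenbud and W.~Neumann, \emph{Three-dimensional link theory
and invariants of plane curve singularities}, Ann. of Math. Stud. 110 (1985).

\bibitem[ET]{ET} Y.~Eliashberg and W.~Thurston, \emph{Confoliations}, Univ.
Lecture Ser. 13, Amer. Math. Soc. (1998).

\bibitem[ETW]{ETW} M.~Ehrig, D.~Tubbenhauer and P.~Wedrich, \emph{Functoriality
of colored link homologies}, Proc. Lond. Math. Soc. 117 (2018).

\bibitem[G1]{G1} D.~Gabai, \emph{Foliations and the topology of 3-manifolds},
J. Differential Geom. 18 (1983).

\bibitem[G3]{G3} D.~Gabai, \emph{Foliations and the topology of 3-manifolds III},
J. Differential Geom. 26 (1987).

\bibitem[GL]{GL} O.~S.~Gujral and A.~S.~Levine, \emph{Khovanov homology and
cobordisms between split links}, J. Topol. 15 (2022).

\bibitem[HR]{HR} M.~Hedden and K.~Raoux, \emph{Knot Floer homology and relative
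adjunction inequalities}, Selecta Math. 29 (2023).

\bibitem[Ka]{Ka} U.~Kaiser, \emph{Bar-Natan theory and tunneling between
incompressible surfaces in 3-manifolds}, arXiv:2211.01937.

\bibitem[KM]{KM} P.~B.~Kronheimer and T.~S.~Mrowka, \emph{Scalar curvature and
the Thurston norm}, Math. Res. Lett. 4 (1997).

\bibitem[KR]{KR} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and
link homology}, Fund. Math. 199 (2008).

\bibitem[MMSW]{MMSW} C.~Manolescu, M.~Marengon, S.~Sarkar and M.~Willis,
\emph{A generalization of Rasmussen's invariant, with applications to surfaces in
some four-manifolds}, Duke Math. J. 172 (2023).

\bibitem[MW]{MW} C.~Manolescu and M.~Willis, \emph{A Rasmussen invariant for
links in $\R P^3$}, arXiv:2301.09764.

\bibitem[MWW1]{MWW1} S.~Morrison, K.~Walker and P.~Wedrich, \emph{Invariants of
4-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022).

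\bibitem[MWW2]{MWW2} K.~Morrison, K.~Walker and P.~Wedrich, \emph{Invariants of
surfaces in smooth 4-manifolds from link homology}, arXiv:2401.06600.

\bibitem[OS]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and genus
bounds}, Geom. Topol. 8 (2004).

\bibitem[QW]{QW} H.~Queffelec and P.~Wedrich, \emph{Khovanov homology and
categorification of skein modules}, Quantum Topol. 12 (2021).

\bibitem[Ra]{Ra} J.~Rasmussen, \emph{Khovanov homology and the slice genus},
Invent. Math. 182 (2010).

\bibitem[ReW]{ReW} Q.~Ren and M.~Willis, \emph{Khovanov homology and exotic
4-manifolds}, arXiv:2402.10452.

\bibitem[RoW]{RoW} L.-H.~Robert and E.~Wagner, \emph{A closed formula for the
evaluation of foams}, Quantum Topol. 11 (2020).

\bibitem[RsW]{RsW} D.~E.~V.~Rose and P.~Wedrich, \emph{Deformations of colored
$\mathfrak{sl}_N$ link homologies via foams}, Geom. Topol. 20 (2016).

\bibitem[T]{T} W.~P.~Thurston, \emph{A norm for the homology of 3-manifolds},
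Mem. Amer. Math. Soc. 59 (1986), no.~339.

\end{thebibliography}

\end{document}
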